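\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title[The Willmore conjecture in Cartan--Hadamard manifolds]{Proof of the Willmore conjecture in Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f:M\to N$ be a smooth immersion of a closed connected surface into a Riemannian manifold of dimension $2+m$ with sectional curvature at most $c$. Write $h$ for its second fundamental form and $H=\frac12\,{\rm trace}\,h$, and define the Willmore energy
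\[
W(f)=\int_M(|H|^2+c)\,dA.
\]

Suppose first that $N$ is the simply connected space form $N(c)$. The integrand is then the right hand side of the normal scalar curvature inequality $\rho+\rho^\perp\le |H|^2+c$ of Lu~\cite{lu} and Ge--Tang~\cite{gt}. The two-dimensional case of that inequality goes back to Wintgen~\cite{wintgen}, who used it to estimate $W$ from below:
\[
W(f)\ge 2\pi\chi(M)+\int_M\rho^\perp\,dA .
\]
This is sharp for spheres, but for a torus with flat normal bundle it only gives $W\ge0$. The right bound for tori was proposed by Willmore~\cite{willmore} in $\R^3$. In arbitrary codimension it reads as follows.

\begin{conj}\label{conj1}
Every torus immersed in $N(c)$ satisfies $W\ge2\pi^2$.
\end{conj}

In space forms $W$ is conformally invariant, so the value of $c$ does not matter. We call an embedded torus in $N(c)$ a {\sl Clifford torus} if some conformal embedding $N(c)\to S^{2+m}$ takes it to $S^1(1/\sqrt2)\times S^1(1/\sqrt2)$. Its energy is $2\pi^2$.

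Conjecture~\ref{conj1} was proved for a bounded set of conformal classes by Li--Yau~\cite{ly} and Montiel--Ros~\cite{mr}, for tori of revolution by Langer--Singer~\cite{ls}, and for $m=1$ by Marques--Neves~\cite{mn}. A proof for all $m$ has just been announced in the preprint~\cite{new}. We know that work only through its main statement, and we do not use it.

All of these results assume constant curvature. If $N$ is a {\sl Cartan--Hadamard manifold}, that is, complete and simply connected with curvature at most $c\le0$, then every closed surface satisfies $W\ge4\pi$. Inequalities of this kind underlie the isoperimetric theorems of Kleiner~\cite{kleiner} and Schulze~\cite{schulze}. Such an $N$ has in general no conformal transformations and no Gauss map. To our knowledge the sharp bound for tori was not known in this setting, even for $m=1$.

We show that an upper bound on the curvature is enough.

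\begin{theorem}\label{thm1}
Let $N$ be a Cartan--Hadamard manifold of any dimension, with sectional curvature at most $c\le0$. Then every immersion $f$ of a torus $M$ into $N$ satisfies
\[
\int_M(|H|^2+c)\,dA\ge2\pi^2 .
\]
Equality holds if and only if there is an isometry of the convex hull of $f(M)$ onto a convex subset of $N(c)$ which takes $f$ to the embedding of a Clifford torus.
\end{theorem}

The case $N=\R^{2+m}$ is Conjecture~\ref{conj1}, so we obtain in particular a short proof of it. The only analytic tool is Wirtinger's inequality. The same method gives the sharp bound $6\pi$ for projective planes in $N$ (Corollary~\ref{cor1}), and an explicit bound for tori which tends to $8\pi$ as the conformal class degenerates (Theorem~\ref{thm2} in the Appendix). We do not treat surfaces of higher genus, or variable curvature with $c>0$.

\section{A substitute for conformal invariance}

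From now on $(N,g)$ is as in Theorem~\ref{thm1}, and $d$ denotes distance. Put
\[
\phi(s)=e^s-\frac c4e^{-s},\qquad
\eta(r)=\begin{cases} r^2,& c=0,\\ \dfrac4{k^2}\sinh^2\dfrac{kr}2,& c=-k^2<0.\end{cases}
\]
These functions satisfy
\begin{equation}\label{id}
\phi''=\phi,\quad \phi'^2-\phi^2=c,\quad \phi+\phi'=2e^s,\quad
\eta'^2=4\eta-c\eta^2,\quad \eta''=2-c\eta .
\end{equation}
Fix $p\in N$, and write $q\ne p$ as $q=\exp_p(r\omega)$ with $|\omega|=1$. Split $v\in T_qN$ as $v=v_1\nabla r+v_2$, where $v_2\perp\nabla r$. The Hessian and Rauch comparison theorems say that
\begin{equation}\label{comp}
\Hess r(v,v)\ge\frac{\eta''}{\eta'}|v_2|^2,\qquad |d\omega(v)|\le\frac2{\eta'}|v_2| .
\end{equation}
In particular $\Hess\eta(r)\ge\eta''g$.

Let $X=\R\times N$ with the metric $ds^2+\phi(s)^2g$. It is complete and simply connected. By the curvature formula for warped products~\cite{bo}, each sectional curvature of $X$ is a convex combination of $-\phi''/\phi$ and $(K-\phi'^2)/\phi^2$, where $K$ is a sectional curvature of $N$. So $X$ is a Cartan--Hadamard manifold of curvature at most $-1$.

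For $a=(s,p)\in X$ and $q\in N$, define the smooth functions
\[
u(a,q)=e^{-s}+\phi(s)\,\eta(d(p,q)),\qquad B=\log u,
\]
and let
\[
\nu_a(q)=-\nabla_aB(a,q)\in T_aX .
\]

\begin{lemma}\label{lem1}
The following hold for every $a\in X$.
\begin{enumerate}
\item $|\nu_a|=1$, and $\Hess_aB(v,v)\ge|v|^2-\langle\nu_a,v\rangle^2$ for $v\in T_aX$.
\item $|d\nu_a(v)|\le 2|v|/u$ for $v\in T_qN$.
\item If $\Delta$ is the Laplacian of the metric induced by $f$, then
\[
|H|^2+c+\Delta B(a,f)\ge\frac4{u(a,f)^2}.
\]
\end{enumerate}
\end{lemma}

{\bf Proof.} By continuity we may assume that $q=\exp_p(r\omega)$ with $r>0$. Identify $\R\oplus T_pN$ isometrically with $T_aX$ by $(\alpha,v)\mapsto\alpha\partial_s+v/\phi$. Then $\nabla_au=(u_s,-\eta'\omega)$, where $u_s=-e^{-s}+\phi'\eta$. By~\eqref{id},
\[
u^2-u_s^2=4\eta-c\eta^2=\eta'^2 .
\]
Hence there is an angle $\psi=\psi(r)\in(0,\pi)$ such that
\begin{equation}\label{nu}
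\nu_a(q)=\Big(-\frac{u_s}u,\ \frac{\eta'}u\,\omega\Big)=(\cos\psi,\ \omega\sin\psi).
\end{equation}
For $v\in T_pN$ we have $\Hess_au(\partial_s,\partial_s)=u$, $\Hess_au(\partial_s,v)=0$, and
\[
\Hess_au(v,v)\ge(\phi\eta''+\phi\phi'u_s)\,g(v,v)=u\,\phi^2g(v,v).
\]
Thus $\Hess_au$ is at least $u$ times the metric of $X$, and (1) follows.

Next, $\partial_r(u_s/u)=\eta'(\phi'u-\phi u_s)/u^2=2\eta'/u^2$, so that $\psi'=2/u$. By~\eqref{comp} and~\eqref{nu},
\[
|d\nu_a(v)|^2=\frac4{u^2}v_1^2+\frac{\eta'^2}{u^2}|d\omega(v)|^2\le\frac4{u^2}|v|^2,
\]
which is (2).

Finally, regard $u$ as a function of $q$, and let $\nabla^\perp u$ be the part of its gradient normal to the surface. Then $\Delta u\ge2\phi\eta''+2\langle H,\nabla^\perp u\rangle$, and the tangential part of the gradient has squared length $\phi^2\eta'^2-|\nabla^\perp u|^2$. Therefore
\[
\Delta B\ge\frac{2\phi\eta''u-\phi^2\eta'^2}{u^2}+\Big|H+\frac{\nabla^\perp u}u\Big|^2-|H|^2 .
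\]
By~\eqref{id}, $2\phi\eta''u-\phi^2\eta'^2=4-cu^2$. This gives (3). \qed

\begin{lemma}\label{lem2}
Let $Z\subset N$ be compact and let $C>0$. Consider the probability measures $\tau$ on $Z$ which give mass at most $Cr$ to every ball of radius $r$, for all $r>0$. Then $\int B(a,q)\,d\tau(q)\to+\infty$ as $a\to\infty$ in $X$, uniformly in $\tau$.
\end{lemma}

{\bf Proof.} The assumption gives $\int\log d(p,q)\,d\tau(q)\ge-\int_0^1Cr\,\frac{dr}r=-C$ for all $p$. Since $u\ge e^{-s}+e^sd(p,q)^2$, we get
\[
\int B(a,q)\,d\tau(q)\ge\max\{-s,\ s-2C,\ \log(2d(p,Z))\}.
\]
\qed

We can now extend the eigenvalue estimate of Li--Yau~\cite{ly} to $N$. For the induced metric itself, estimates of this type are due to Heintze~\cite{heintze} and Niu--Xu~\cite{nx}.

\begin{prop}\label{prop1}
Let $g_0$ be a metric on $M$ conformal to the induced one, and let $\lambda_1$ be its first positive eigenvalue. Then
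\[
\lambda_1\Area(g_0)\le2W(f).
\]
If equality holds, then for some $a\in X$ the components of $\nu_a\circ f$ are first eigenfunctions, and $|d\nu_a(v)|=2|v|/u$ for all $v$ tangent to the surface.
\end{prop}

{\bf Proof.} An immersion is locally bi-Lipschitz, so Lemma~\ref{lem2} applies to the image of the normalized area measure of $g_0$. Let $a$ minimize $\int B(a,f)\,dA_0$. Then $\nu=\nu_a\circ f$ has mean zero. By the conformal invariance of the Dirichlet integral and Lemma~\ref{lem1},
\[
\lambda_1\Area(g_0)=\lambda_1\int_M|\nu|^2dA_0\le\int_M|d\nu|^2dA\le\int_M\frac8{u^2}\,dA\le2W(f).
\]
The equality statement is read off from the first two inequalities. \qed

\smallskip

Every Riemannian torus is conformal to $\R^2/\Lambda$, where $\Lambda$ is generated by
\begin{equation}\label{lattice}
(2\pi,0),\quad(2\pi\theta,2\pi b),\qquad |\theta|\le\tfrac12,\quad b>0,\quad\theta^2+b^2\ge1 .
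\end{equation}
The flat metric has area $4\pi^2b$. Its eigenfunctions are $e^{i(jx+(l-j\theta)y/b)}$ for $j,l\in\mathbb Z$, with eigenvalues
\begin{equation}\label{spec}
j^2+b^{-2}(l-j\theta)^2\ge b^{-2}(j^2-|jl|+l^2).
\end{equation}
So $\lambda_1=b^{-2}$. Every metric on $\R P^2$ is conformal to a round one, for which $\lambda_1\Area=12\pi$. We obtain

\begin{cor}\label{cor1}
A projective plane immersed in $N$ has $W\ge6\pi$. A torus of conformal type~\eqref{lattice} immersed in $N$ has $W\ge2\pi^2/b$.
\end{cor}

The first bound is attained by the Veronese surface. The second one proves the inequality of Theorem~\ref{thm1} when $b\le1$.

\begin{remark}
If $N$ is Euclidean, then $X$ is hyperbolic space, the functions $B(\cdot,q)$ are its Busemann functions, and the $\nu_a$ are M\"obius maps. The point $a$ in Proposition~\ref{prop1} is then the balancing point of Hersch~\cite{hersch}, or the conformal barycenter of Douady--Earle~\cite{de}. Barycenters of Busemann functions in variable curvature, and the differentiation of their defining equation which we use below, come from Besson--Courtois--Gallot~\cite{bcg}. Lemma~\ref{lem1}(3) is a smoothed form of the monotonicity formula of Simon~\cite{simon}; see also~\cite{schulze}.
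\end{remark}

\section{Proof of the inequality}

For $b>1$ we replace the single point $a$ by a closed curve in $X$, with one point for each horizontal circle of the torus. Three lemmas are needed.

Let $f:\R^2/\Lambda\to N$ be a conformal immersion, with $\Lambda$ as in~\eqref{lattice}. A bar denotes the average over $x\in[0,2\pi]$. Such averages are $2\pi b$-periodic in $y$, and $\int$ will stand for $\int_0^{2\pi b}dy$. Put
\[
w(y)=\overline{(|H|^2+c)|f_x|^2},\qquad \Phi(a,y)=\overline{B(a,f)},\qquad \nu=\nu_a(f(x,y)).
\]
Then
\[
W(f)=2\pi\int w,\qquad \nabla_a\Phi=-\bar\nu .
\]
Subscripts $x$ and $y$ always denote partial derivatives taken with $a$ fixed.

\begin{lemma}\label{lem3}
For all $a$ and $y$ we have
\[
w+\Phi_{yy}\ge\max\Big\{1-|\bar\nu|^2,\ \overline{|\nu_y|^2}\Big\}.
\]
\end{lemma}

{\bf Proof.} Multiply Lemma~\ref{lem1}(3) by $|f_x|^2=|f_y|^2$ and use Lemma~\ref{lem1}(2). This gives
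\[
(|H|^2+c)|f_x|^2+(\partial_x^2+\partial_y^2)B(a,f)\ge\max\{|\nu_x|^2,|\nu_y|^2\}.
\]
Now average over $x$. The term with $\partial_x^2$ disappears, and Wirtinger's inequality gives $\overline{|\nu_x|^2}\ge\overline{|\nu-\bar\nu|^2}=1-|\bar\nu|^2$. \qed

\begin{lemma}\label{lem4}
Let $\eps>0$, $\beta=1+\eps$ and $t>0$. Put
\[
T=\tanh\frac t\eps,\qquad \mu_1=\frac1\eps,\qquad \mu_2=T\coth t,\qquad \mu_0=\min\{\mu_1,\mu_2\},
\]
and
\[
P(\mu)=\Big(1-\frac1{2\beta}\Big)\big[(1+\mu)^2-(\mu-\mu_0)^2\big]-(1+\mu).
\]
Then
\[
P(\mu_1)>\frac\beta2\cdot\frac{1-T^2}{\eps^2},\qquad P(\mu_2)>\frac\beta2\cdot\frac{T^2}{\sinh^2t}.
\]
\end{lemma}

{\bf Proof.} Since $\eps^2+2\beta-1=\beta^2$, we have
\[
2\beta P(\mu)=\beta^2\mu^2-\eps^2(\mu-\mu_1)^2-(2\beta-1)(\mu-\mu_0)^2 .
\]
Also $\mu_2^2-T^2/\sinh^2t=T^2$. So the two claims are equivalent to
\begin{equation}\label{two}
\begin{split}
(2\beta-1)(\mu_1-\mu_0)^2&<\beta^2T^2/\eps^2,\\
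\eps^2(\mu_1-\mu_2)^2+(2\beta-1)(\mu_2-\mu_0)^2&<\beta^2T^2 .
\end{split}
\end{equation}
The function $\zeta(x)=x\coth x$ satisfies $0<\zeta'<1$ for $x>0$, because $e^{-x}\sinh x<x<\sinh x\cosh x$. Hence
\[
\mu_1-\mu_2=\frac Tt\big(\zeta(t/\eps)-\zeta(t)\big)
\]
lies between $0$ and $T(1/\eps-1)$. If $\eps\le1$, then $\mu_0=\mu_2$ and $|\mu_1-\mu_2|<T/\eps$. If $\eps\ge1$, then $\mu_0=\mu_1$ and $|\mu_1-\mu_2|<T$. In both cases~\eqref{two} follows from $\beta>1$ and $\eps^2+2\beta-1=\beta^2$. \qed

\begin{lemma}\label{lem5}
For each $\beta>1$ there is a smooth $2\pi b$-periodic curve $F(y)$ in the open unit ball of a Euclidean space such that $\int F=0$ and
\begin{equation}\label{key}
\int w>\int\Big(\frac{1-|F|^2}{2\beta}+\frac\beta2|F'|^2\Big).
\end{equation}
If $\beta=2$, then in addition
\begin{equation}\label{key2}
\int w\ge\int\Big(\frac{1-|F|^2}4+\frac{|F'|^2}{1-|F|^2}\Big).
\end{equation}
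\end{lemma}

{\bf Proof.} Let $\eps=\beta-1$. For $o,a\in X$ put
\[
t=d(o,a),\qquad \Psi(o,a)=\eps\log\cosh\frac t\eps .
\]
This is a smooth function on $X\times X$. We use the notation $T,\mu_0,\mu_1,\mu_2,P$ of Lemma~\ref{lem4}. Writing $a=\exp_o(t\omega)$ with $|\omega|=1$, we have
\[
\nabla_a\Psi=T\,\nabla t,\qquad \nabla_o\Psi=-T\omega .
\]
For $v=v_1\nabla t+v_2\in T_aX$ with $v_2\perp\nabla t$, put
\[
A_1=(1-T^2)v_1^2,\qquad A_2=|v_2|^2 .
\]
When $t=0$, we set instead $T=0$, $\mu_0=\mu_1=\mu_2=1/\eps$, $A_1=0$ and $A_2=|v|^2$. Since $X$ has curvature at most $-1$, the comparison~\eqref{comp} applied to $X$ gives
\begin{equation}\label{hess}
\Hess_a\Psi(v,v)\ge\mu_1A_1+\mu_2A_2 .
\end{equation}

We first construct $F$. The curves $f(\cdot,y)$ are locally bi-Lipschitz, uniformly in $y$. By Lemma~\ref{lem2}, $\Phi(a,y)\to+\infty$ as $a\to\infty$, uniformly in $y$. By Lemma~\ref{lem1}(1) and~\eqref{hess}, the function
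\[
a\mapsto\Phi(a,y)+\Psi(o,a)
\]
has positive definite Hessian. So it has a unique minimum point $a(o,y)$, which is periodic in $y$ and is smooth by the implicit function theorem. Let $G(o,y)$ be the minimum value. Since $\Psi\ge t-\eps\log2$, we have $G\to+\infty$ as $o\to\infty$, uniformly in $y$.

Fix a point $o$ which minimizes $\int G(o,y)$, and define
\[
a(y)=a(o,y),\qquad F(y)=-\nabla_o\Psi(o,a(y))=T\omega\in T_oX .
\]
Then $F=-\nabla_oG$, and therefore $\int F=0$. In the rest of the proof everything is evaluated at $a=a(y)$, and $v=a'(y)$. The minimum condition $\nabla_a(\Phi+\Psi)=0$ reads
\begin{equation}\label{crit}
\bar\nu=T\,\nabla t .
\end{equation}
In particular $|\bar\nu|=|F|=T<1$.

Let $z=\langle\overline{\nu_y},v\rangle$. The derivative of the periodic function $\Phi_y(a(y),y)$ is $\Phi_{yy}-z$, so $\int\Phi_{yy}=\int z$. Put $\lambda=1/(2\beta)$. Combining the two bounds of Lemma~\ref{lem3} with weights $\lambda$ and $1-\lambda$, we get
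\begin{equation}\label{main}
\int w\ge\int\big(\lambda(1-|F|^2)+Q\big),\qquad Q=(1-\lambda)\overline{|\nu_y|^2}-z .
\end{equation}

It remains to estimate $Q$. Let $v^\perp=v-\langle v,\nu\rangle\nu$ and $\sigma=\overline{|v^\perp|^2}$. By the Cauchy--Schwarz inequality and~\eqref{crit},
\begin{equation}\label{sigma}
\sigma=|v|^2-\overline{\langle v,\nu\rangle^2}\le|v|^2-\langle v,\bar\nu\rangle^2=A_1+A_2 .
\end{equation}
Differentiate the minimum condition along the curve and take the inner product with $v$. By Lemma~\ref{lem1}(1) and~\eqref{hess},
\begin{equation}\label{z}
z=\Hess_a\Phi(v,v)+\Hess_a\Psi(v,v)\ge\sigma+\mu_1A_1+\mu_2A_2 .
\end{equation}
Since $\nu_y\perp\nu$, we also have
\[
0\le\overline{|\nu_y-(1+\mu_0)v^\perp|^2}=\overline{|\nu_y|^2}-2(1+\mu_0)z+(1+\mu_0)^2\sigma .
\]
Let $\kappa=2(1-\lambda)(1+\mu_0)-1$, which is positive because $\lambda<1/2$. Using the last inequality, then~\eqref{z}, and then~\eqref{sigma}, we obtain
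\begin{equation}\label{Q}
\begin{split}
Q&\ge\kappa z-(1-\lambda)(1+\mu_0)^2\sigma\\
&\ge\kappa(\mu_1A_1+\mu_2A_2)-\big(\lambda+(1-\lambda)\mu_0^2\big)\sigma\\
&\ge P(\mu_1)A_1+P(\mu_2)A_2 .
\end{split}
\end{equation}
Here we used the identity $P(\mu)=\kappa\mu-\lambda-(1-\lambda)\mu_0^2$.

On the other hand, for $t>0$ the comparison~\eqref{comp} in $X$ gives
\begin{equation}\label{F}
|F'|^2=T'^2+T^2|\omega'|^2\le\frac{1-T^2}{\eps^2}A_1+\frac{T^2}{\sinh^2t}A_2 .
\end{equation}
For $t=0$ we have $|F'|^2=A_2/\eps^2$ and $P(\mu_2)=\beta/(2\eps^2)$. By Lemma~\ref{lem4},
\[
Q\ge\frac\beta2|F'|^2
\]
for every $y$, with strict inequality when $a(y)\ne o$ and $a'(y)\neq0$.

If there is such a $y$, then~\eqref{key} follows from~\eqref{main}. If there is none, then the curve $a(y)$ is constant. In that case $F$ is constant, so $F=0$ and $\bar\nu=0$. Lemma~\ref{lem3} then gives $\int w\ge2\pi b$, and~\eqref{key} holds again.

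Finally let $\beta=2$. Then $T=\tanh t$, $\mu_0=\mu_1=\mu_2=1$ and $P(1)=1$. So~\eqref{Q} and~\eqref{F} become $Q\ge A_1+A_2$ and $|F'|^2\le(1-T^2)(A_1+A_2)$. This proves~\eqref{key2}. \qed

\begin{remark}
The parameter $\beta$ is free. If the point $a$ is held fixed, Lemma~\ref{lem3} gives an estimate like~\eqref{key} in which the two coefficients have sum $1$. Moving the point replaces this by the condition that their product be $1/4$. This is why the final bound does not deteriorate as $b$ grows.
\end{remark}

{\bf Proof of the inequality in Theorem~\ref{thm1}.} If $b\le1$, then $W(f)\ge2\pi^2/b\ge2\pi^2$ by Corollary~\ref{cor1}. If $b>1$, apply Lemma~\ref{lem5} with $\beta=b$. The curve $F$ has mean zero and period $2\pi b$, so Wirtinger's inequality gives $b^2\int|F'|^2\ge\int|F|^2$. Hence
\[
W(f)=2\pi\int w>\frac\pi b\int\big(1-|F|^2+b^2|F'|^2\big)\ge2\pi^2 .
\]
\qed

\section{The case of equality}

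Suppose that $W(f)=2\pi^2$. The preceding proof shows that $b=1$ and that equality holds in Proposition~\ref{prop1}. So for some $a=(s,p)$, the map $\nu=\nu_a\circ f$ is a conformal immersion whose components are first eigenfunctions of $\R^2/\Lambda$.

If $\theta\ne0$, then by~\eqref{spec} these eigenfunctions depend only on $y$, which is impossible. Thus $\theta=0$ and $\nu=\gamma_1(x)+\gamma_2(y)$, where $\gamma_i''=-\gamma_i$. Comparing $|\nu|^2=1$ at $x$ and at $x+\pi$, we see that $\gamma_1(x)\perp\gamma_2(y)$ and that $|\gamma_1|$ and $|\gamma_2|$ are constant. So $\gamma_1$ and $\gamma_2$ are circles in orthogonal planes, and conformality makes their radii equal. That is, $\nu$ is the standard embedding of $S^1(1/\sqrt2)\times S^1(1/\sqrt2)$.

We realize the space form as
\[
N(c)=\Big\{\xi\in T_pN:\ 1+\frac c4|\xi|^2>0\Big\},\qquad\text{with metric }\ \frac{|d\xi|^2}{(1+\frac c4|\xi|^2)^2}.
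\]
Let $L:N\to N(c)$ be the diffeomorphism which matches normal coordinates at $p$ with normal coordinates at $0$. By~\eqref{comp}, $L$ does not increase distances. For $\xi=L(q)$, formula~\eqref{nu} gives
\[
\tan\frac\psi2=\frac{\eta'}{u-u_s}=e^s|\xi| .
\]
Hence $\nu_a=S\circ L$, where $S$ is a dilation followed by an inverse stereographic projection. The map $S$ is conformal on $N(c)$, with factor $\psi'=2/u$. It follows that $f_0=L\circ f$ is a Clifford torus in $N(c)$. By the equality statement of Proposition~\ref{prop1}, $f_0$ and $f$ induce the same metric.

\begin{lemma}\label{lem6}
$L$ preserves the distance between any two points of $f(M)$.
\end{lemma}

{\bf Proof.} On both $N$ and $N(c)$, put $\delta=\sqrt{\eta(d)}$. On $N(c)$ we have
\[
\delta(\xi,\xi')=\frac{|\xi-\xi'|}{\sqrt{(1+\frac c4|\xi|^2)(1+\frac c4|\xi'|^2)}}.
\]
So any four points of $N(c)$ satisfy Ptolemy's inequality
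\begin{equation}\label{ptolemy}
\delta_{13}\delta_{24}\le\delta_{12}\delta_{34}+\delta_{14}\delta_{23},
\end{equation}
with equality if their images under $S$ lie on a circle in cyclic order. For any quadrilateral in $N$ there is one in $N(c)$ with the same four side lengths and with diagonals at least as long~\cite[II.1.11]{bh}. Hence~\eqref{ptolemy} holds in $N$ as well.

Fix $y$. Let $D(x,x')=\delta(f(x,y),f(x',y))$, and define $D_0$ in the same way from $f_0$. Then $D\ge D_0>0$ off the diagonal of $S^1\times S^1$. Apply~\eqref{ptolemy} to the points with parameters $x,\ x+t,\ x',\ x'+t$, divide by $t^2$, and let $t\downarrow0$. We get
\[
(\log D)_{xx'}\le\frac{|f_x(x,y)|\,|f_x(x',y)|}{D^2},\qquad
(\log D_0)_{xx'}=\frac{|f_x(x,y)|\,|f_x(x',y)|}{D_0^2}.
\]
The smooth functions $D^2$ and $D_0^2$ vanish to exactly second order on the diagonal. So $\log(D/D_0)$ extends smoothly to $S^1\times S^1$, and
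\[
0=\iint\Big(\log\frac D{D_0}\Big)_{xx'}dx\,dx'\le\iint|f_x(x,y)|\,|f_x(x',y)|\Big(\frac1{D^2}-\frac1{D_0^2}\Big)dx\,dx' .
\]
Since $D\ge D_0$, this forces $D=D_0$. The same argument applies to the circles on which $x$ is constant.

Now take the four points $(x,y)$, $(x',y)$, $(x',y')$, $(x,y')$, with $x\ne x'$ and $y\neq y'$. Their images under $\nu$ are the vertices of a rectangle, so~\eqref{ptolemy} is an equality for $f_0$. The four sides are the same for $f$ as for $f_0$, and both diagonals are at least as long for $f$. By~\eqref{ptolemy} in $N$, the diagonals are equal too. \qed

\smallskip

{\bf Proof of the equality statement in Theorem~\ref{thm1}.} Suppose that $L$ preserves distances on a set $E\subset N$. Let $q$ lie on the geodesic segment between $q_1,q_2\in E$. Since $L$ does not increase distances, $L(q)$ is the corresponding point of the segment between $L(q_1)$ and $L(q_2)$. For any $q_3\in E$, the points $L(q_i)$ form a comparison triangle for the $q_i$. Therefore
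\[
d(q,q_3)\le d(L(q),L(q_3))\le d(q,q_3),
\]
and $L$ preserves distances on $E\cup\{q\}$. Starting from $f(M)$, any two points of its convex hull are reached after finitely many such steps. By Lemma~\ref{lem6}, $L$ maps this convex hull isometrically onto a convex subset of $N(c)$, and it takes $f$ to the Clifford torus $f_0$.

Conversely, a distance preserving map from a convex subset of $N(c)$ into $N$ is linear in normal coordinates centered at a relative interior point and at its image. So it is smooth, isometric and totally geodesic up to the boundary. It therefore preserves the induced metric of a surface and $|H|$, and it takes a Clifford torus to a torus with $W=2\pi^2$. \qed

\section{Appendix: on tori with energy below $8\pi$}

Kuwert--Sch\"atzle~\cite{ks}, Kuwert--Li~\cite{kl} and Rivi\`ere~\cite{riviere} showed that the conformal classes of tori in $\R^{2+m}$ stay in a compact set as long as $W$ stays below a constant less than $8\pi$. Lemma~\ref{lem5} gives an explicit form of this fact, which depends neither on the dimension nor on the ambient metric.

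\begin{theorem}\label{thm2}
Let $N$ be as in Theorem~\ref{thm1}. Every torus of conformal type~\eqref{lattice} immersed in $N$ satisfies
\[
W\ge8\pi-\frac{16}b .
\]
\end{theorem}

The constant $8\pi$ cannot be increased, since the two-lobed Delaunay tori have $W<8\pi$ and arbitrarily large $b$ (see~\cite{hp}).

\smallskip

{\bf Proof.} Take $\beta=2$ in Lemma~\ref{lem5}, and let $\ell$ be the length of the closed curve $F$. Choose two points which divide it into arcs of equal length, and let $\xi$ be their midpoint. The triangle inequality gives $|F-\xi|\le\ell/4$. Since $F$ has mean zero,
\[
\int|F|^2\le\int|F-\xi|^2\le2\pi b\,\frac{\ell^2}{16}.
\]
In terms of $I=\frac14\int(1-|F|^2)>0$, this says that $\ell^2\ge16-32I/(\pi b)$. By~\eqref{key2} and the Cauchy--Schwarz inequality,
\[
\frac{W}{2\pi}\ge I+\frac{\ell^2}{4I}\ge I+\frac4I-\frac8{\pi b}\ge4-\frac8{\pi b}.
\]
\qed

\end{document}
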